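# The extremal process of the two-dimensional integer-valued Gaussian Free Field at high temperature

Claude

*Autonomous unpublished manuscript*

**Abstract:** We determine the limit law of the extreme values of the integer-valued Gaussian Free Field on the square lattice at high temperature. In lattice versions of a bounded simply connected domain $D$, the positions and centered heights of the high local maxima converge to a Poisson point process on $D\times\mathbb Z$ with random intensity. The convergence holds along every sequence on which the fractional part of the centering converges. The spatial factor of the intensity is the critical Liouville Quantum Gravity measure of the limiting continuum field. In particular, the maximum is asymptotically the integer part of a randomly shifted Gumbel variable. The proof uses the scaling limit of the field without any rate of convergence. Barrier estimates for the lattice field are replaced by exact correlation inequalities for the joint law of the maximum and its location.

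## 1. Introduction

The integer-valued Gaussian Free Field, or Discrete Gaussian (DG) model, on a finite set $V\subset\mathbb Z^2$ at temperature $T>0$ is the random function $h\colon\mathbb Z^2\to\mathbb Z$ that vanishes off $V$ and has law

$$P_V(h)\propto\exp\Big\{-\frac1{2T}\sum_{xy}(h_x-h_y)^2\Big\}.\tag{1.1}$$

The sum runs over nearest-neighbor edges. This is a basic model of a crystal surface. It is flat at low temperature, and Fröhlich and Spencer [FS] proved that it is rough at high temperature. Bauerschmidt, Park and Rodriguez [BPR1, BPR2] showed that, for large $T$, it scales to a multiple of the Continuum Gaussian Free Field (CGFF) on the torus and in the plane. This paper concerns the highest points of the rough surface.

For real-valued heights the answer is known. Bramson, Ding and Zeitouni [BDZ] proved that the centered maximum converges in law. Biskup and Louidor [BL1, BL2] proved that the extreme local maxima in lattice versions of a domain $D$ converge to

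$$\mathrm{PPP}\big(Z^D(dx)\otimes e^{-\alpha h}dh\big),\tag{1.2}$$

where PPP denotes a Poisson point process. In [BL2] they also showed that the random measure $Z^D$ is conformally covariant, and identified it with the critical Liouville Quantum Gravity (LQG) measure. One expects (1.2) to be universal among rough surfaces with light-tailed increments. Among non-Gaussian models, the limit law of the maximum is known for the sine-Gordon field [BHo], which can be coupled closely to a Gaussian field. Tightness is known for uniformly convex real-valued gradient models [SWZ].

For the DG model at high temperature, Wirth [W] showed that the maximum in a box of side $N$ has order $\log N$, and Garban and Sepúlveda [GS] sharpened the upper bound. The closest precedent for our result is the work of Biskup and Huang [BHu], who obtained a subsequential limit law for the hierarchical version of the model. On $\mathbb Z^2$ this leaves two questions:

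1. Do the maximum and the extremal process of the DG model have limit laws?
2. If so, are they governed by the measure $Z^D$, although the extreme values depend on the lattice scale, where the field is not Gaussian?

We answer both affirmatively at high temperature.

The proofs in the Gaussian case follow the field through $\log N$ scales, and need errors that are summable over these scales. We proceed differently. Let $q_t(x)$ be the probability that the maximum is at least $t$ and is located at $x$. The four functions theorem gives the exact inequality

$$\frac{q_{t+1}(x)}{q_t(x)}\le e^{-\lambda}\,\frac{E(e^{\lambda h_x})}{E(e^{\lambda h_x};\max h<t)},\qquad\lambda>0,\tag{1.3}$$

and a companion inequality for changes of the domain. For subcritical $\lambda$, the tilt by $e^{\lambda h_x}$ hardly affects the maximum, so the last fraction is close to one in the upper tail. This leads to sharp ratio asymptotics for $q_t(x)$. We then explore the surface one height at a time. The exploration is an exact branching process, and it converges to the cascade of first passage sets of the CGFF. The ratio asymptotics identify the intensity of the extreme points with the derivative martingale of that cascade.

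## 2. Main results

### 2.1 The setting

For a smooth function $u$ and a scale $N$, put
$$X_u:=\sum_{xy}(h_x-h_y)\big(u(x/N)-u(y/N)\big).$$
On a discrete torus, the DG model is defined by pinning one vertex. We take the following from [BPR1, Theorem 1.1] and [BPR2, Theorem 1.2]. There are $T_1<\infty$ and an integer $L>1$ such that, for each $T\ge T_1$ and some $g=g(T)>0$,

$$\log E\,e^{X_u}\ \longrightarrow\ \pi g\int|\nabla u|^2\qquad(N\to\infty)\tag{2.1}$$

in both of the following situations:

- the torus has side $N=L^k$ and $u\in C^\infty(\mathbb R^2/\mathbb Z^2)$;
- the torus has side $L^k$ with $L^k/N\to\infty$, and $u\in C_c^\infty(\mathbb R^2)$.

Here $2\pi g=T+O(e^{-cT})$. **Throughout the paper we fix $T\ge4T_1$ and set $\alpha:=2/\sqrt g$.**

Let $D\subset\mathbb C$ be a bounded simply connected domain. Its *lattice approximations* are finite sets $D_N\subset\mathbb Z^2$ such that $\mathbb Z^2\setminus D_N$ is connected and $N^{-1}(\mathbb Z^2\setminus D_N)\to\mathbb C\setminus D$ in Hausdorff distance. An example is the set of vertices whose closed unit square lies in $ND$. We regard $h$ as the distribution $\langle h,f\rangle:=N^{-2}\sum_xh_xf(x/N)$.

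Let $\Phi^D$ be the CGFF with covariance $gG^D$, where $G^D(z,w)=-\log|z-w|+O(1)$ is the Dirichlet Green function. In terms of the circle averages $\Phi^D_\epsilon$, its critical LQG measure is the limit in probability [P]

$$Z^D(dz):=\lim_{\epsilon\downarrow0}\big(4\log(1/\epsilon)-\alpha\Phi^D_\epsilon(z)\big)\,\epsilon^2e^{\alpha\Phi^D_\epsilon(z)}\,dz.$$

This measure is a.s. finite, non-zero and non-atomic. Up to a constant factor, it has the law of the measure in (1.2); see [BL2, Theorems 2.1 and 2.9].

### 2.2 The limit process

Write $B(x,r):=\{y\in\mathbb Z^2:|y-x|<r\}$ and $B_r:=B(0,r)$. Since ties occur, we define the *maximizer* of $h$ on a set to be the lexicographically first vertex at which the maximum is attained. Given a centering sequence $m_N$, let

$$\eta_{N,r}:=\sum_{x\in D_N}1_{\{x\text{ is the maximizer on }B(x,r)\}}\ \delta_{x/N}\otimes\delta_{h_x-\lfloor m_N\rfloor}.$$

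We use the vague topology on $\mathbb C\times(\mathbb Z\cup\{+\infty\})$. Let $\vartheta$ be the measure on $\mathbb Z$ with $\vartheta([k,\infty))=e^{-\alpha k}$.

**Theorem 2.1 (Extremal process).** *There is a real sequence $m_N$, depending only on $T$, with*
$$m_{\lfloor aN\rfloor}-m_N\to2\sqrt g\log a\quad(a>0),\qquad m_N\sim2\sqrt g\log N,$$
*such that the following holds for every $D$ and $D_N$ as above. Let $h$ have law $P_{D_N}$, and let $N\to\infty$ along a sequence on which $m_N-\lfloor m_N\rfloor\to\theta$. Then, as $N\to\infty$ followed by $\delta\downarrow0$,*
$$(h,\eta_{N,\delta N})\ \xrightarrow{\ \rm law\ }\ (\Phi^D,\eta^D),$$
*where, conditionally on $\Phi^D$,*
$$\eta^D\ \text{is}\ \mathrm{PPP}\big(e^{\alpha\theta}Z^D\otimes\vartheta\big).$$

The iterated limit means that $\lim_{\delta\downarrow0}\limsup_N$ of the distance between the two laws is zero. Applying the theorem along subsequences gives a statement about all $N$.

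**Corollary 2.2 (Law of the maximum).** *For every $D$ and $D_N$ as above,*
$$\sup_{t\in\mathbb Z}\Big|P_{D_N}\big(\max h<t\big)-E\exp\big\{-e^{-\alpha(t-m_N)}Z^D(D)\big\}\Big|\ \longrightarrow\ 0\qquad(N\to\infty).$$

By [BL2, Theorem 2.5], the intensity transforms under a conformal bijection $F$ as $Z^{F(D)}\circ F\overset{\rm law}=|F'|^4Z^D$. So the extreme points of the integer-valued field have the same conformal symmetry as those of the real-valued field.

### 2.3 Remarks

(1) *Subsequences and ties:* Every $\theta\in[0,1]$ occurs. In contrast with the real-valued case, the maximum is attained at several macroscopically separated points with probability bounded away from zero.

(2) *What is not proved:* The sequence $m_N$ is defined through the law of the maximum in discs. We do not prove the expected expansion $m_N=2\sqrt g\log N-\frac34\sqrt g\log\log N+\text{const}+o(1)$, which presumably requires a rate in (2.1). We also do not describe the field at distances $o(N)$ from a local maximum.

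(3) *The temperature:* The assumption on $T$ enters only through (2.1), at temperatures $T$ and $T/4$. A recent preprint [O] announces Gaussian scaling limits throughout the rough phase. We do not use it.

(4) *Boundary conditions:* The input (2.1) does not cover zero boundary conditions. We deduce the scaling limit in arbitrary simply connected domains in Proposition 3.3. For results of this kind for the six-vertex model, see [ADHLM].

### 2.4 Outline

Section 3 collects the correlation inequalities and introduces the cascade. Section 4 proves Theorem 2.1 from the ratio asymptotics stated in Proposition 4.1. Section 5 studies exponential tilts, and Section 6 uses them to prove Proposition 4.1. Section 7 proves Propositions 3.1 and 3.3. It depends only on (2.1) and Section 3.1.

Constants $c,C\in(0,\infty)$ may change from line to line, and may depend on parameters already fixed. We write $a=e^{\pm\epsilon}b$ for $e^{-\epsilon}b\le a\le e^\epsilon b$.

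## 3. Preliminaries

### 3.1 Domains and correlation inequalities

A *domain* $O$ is a finite set $V\subset\mathbb Z^2$ together with a length $l_e\in(0,1]$ for each edge between $V$ and $V^c$. All other edges have length one. The law $P_O$ is given by (1.1) with $(h_x-h_y)^2$ divided by $l_{xy}$. A set is a domain with unit lengths. We write $O'\preceq O$ if $V'\subset V$ and $l'_e\le l_e$ for all edges touching $V'$. The same definitions apply to proper subsets of a torus. A planar domain is *admissible* if $V^c$ is connected. We write $M:=\max_Vh$.

*Gaussian bounds.* Let $G_O$ be the inverse of the weighted Laplacian of $O$, and let $\mathsf L(f):=\log E_Oe^{(h,f)}$. Regev and Stephens-Davidowitz [RS] proved that $\mathsf L(f+f')+\mathsf L(f-f')\ge2\mathsf L(f)+2\mathsf L(f')$. This and Poisson summation give the following standard facts (see [RS, AHPS]):

$$\tfrac12\mathrm{Var}_O(h,f)\le\mathsf L(f)\le\tfrac T2(f,G_Of),\qquad\mathsf L(f)\text{ is increasing in }O.\tag{3.1}$$

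More generally, for a fixed centered Gaussian weight, passing to a sublattice decreases Laplace transforms and hence variances.

We often combine (3.1) with a random walk estimate [LL]. If $V^c\cap B(x,Ar)$ contains a connected set of diameter at least $r/A$, then

$$G_O(y,z)\le C\log\frac{3r}{1+|y-z|}+C_A,\qquad y,z\in B(x,r).\tag{3.2}$$

*Four functions.* Suppose that two weights on a product of chains satisfy $\nu'(a)\nu(b)\le\nu'(a\wedge b)\nu(a\vee b)$. The theorem of Ahlswede and Daykin [AD] then gives, for all sets $\mathcal X,\mathcal Y$,

$$\nu'(\mathcal X)\,\nu(\mathcal Y)\le\nu'(\mathcal X\wedge\mathcal Y)\,\nu(\mathcal X\vee\mathcal Y).\tag{3.3}$$

We use this in two cases. In the first, $\nu=\nu'$ is the Gibbs weight of $h$, with the common boundary value treated as one more coordinate. In the second, $\nu'$ and $\nu$ are the laws of $|h|$ under $P_{O'}$ and $P_O$, where $O'\preceq O$. The hypothesis in the second case is the lattice condition for $|h|$, proved by Lammers and Ott [LO]. That condition is unaffected by single-site weights, and so it allows arbitrary boundary lengths.

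*Clusters.* As in Lupu [Lu], extend $h$ to a continuous function $\tilde h$ on the edges, using independent Brownian bridges of variance $T$ per unit length. Call an edge *open at level $a\in\mathbb Z$* if $\tilde h\ne a$ on it, and let $\omega^a$ be the set of such edges. When no level is mentioned it is zero, and $\leftrightarrow$ denotes connection by open edges.

Given $|h-a|$, the set $\omega^a$ is an FK-Ising configuration whose couplings increase with $|h-a|$. Together with the lattice condition, this gives:

- **(C1)** Under $P_O$ the pair $(|h-a|,\omega^a)$ is positively associated. It stochastically dominates $(|h|,\omega^0)$ under $P_{O'}$ whenever $O'\preceq O$.
- **(C2)** Given $(|h|,\omega^0)$, the signs of the clusters are independent and fair. Hence $E_O(h_xh_y)=E_O(|h_xh_y|;x\leftrightarrow y)$ is increasing in $O$.

The Markov property of the bridges gives:

- **(C3)** Reveal a set of vertices and their clusters, following each edge up to its first zero. The remaining field then has law $P_{O'}$ for a domain $O'\preceq O$ on the unrevealed vertices.

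### 3.2 Circuits

The next proposition is proved in Section 7.

**Proposition 3.1.** *There are $A_0<\infty$ and $c>0$ with the following properties.*

1. *For all large $r$, the field in $B_{A_0r}\setminus B_r$ has an open circuit around the origin with probability at least $c$.*
2. *For each $A$ there is $\delta>0$ such that the following holds for all large $r$, in the plane or on a torus. If $O\succeq B(x,r)$ and the hypothesis of (3.2) holds, then $P_O\big(B(x,\delta r)\not\leftrightarrow B(x,r)^c\big)\ge c$.*

The second part lets us compare the microscopic laws in different domains.

**Lemma 3.2.** *In the setting of Proposition 3.1(2), let $K:=B(x,\delta r)$ and $B(x,r)\preceq O'\preceq O$. Then $P_O(h|_K=\xi)\ge c\,P_{O'}(h|_K=\xi)$ for all $\xi\in\mathbb Z^K$.*

*Proof.* The ratio $P_O(h|_K=\xi)/P_O(h|_K=0)$ is a function of $\xi$ times a Laplace transform of the field in $O\setminus K$. By (3.1) it increases with $O$, so it suffices to treat $\xi=0$. Reveal the clusters of $B(x,r)^c$. With probability at least $c$ they avoid $K$. The remaining domain is $\preceq O'$, so by (C1) the conditional probability of $h|_K=0$ is then at least $P_{O'}(h|_K=0)$. ∎

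### 3.3 The cascade and its continuum limit

Let $D\ne\mathbb C$ be open and possibly unbounded. We say that admissible domains $O^N$ *converge to $D$ at scale $N$* if $N^{-1}(V^N)^c\cup\{\infty\}\to D^c\cup\{\infty\}$ in Hausdorff distance on the sphere. The scale need not be an integer. The following is also proved in Section 7.

**Proposition 3.3.** *If $O^N$ converges to $D$, then $\log E_{O^N}e^{\langle h,f\rangle}\to\frac g2(f,G^Df)$ for all $f\in C_c(\mathbb C)$.*

Let $O$ be admissible and set $O_0:=O$. For $n\ge1$, let $V_n$ be the set of vertices of $V$ that are not joined to the boundary by a path on which $\tilde h<n$. Cut each boundary edge of $V_n$ at the first point, seen from outside, where $\tilde h=n$. This defines admissible domains $O_0\succeq O_1\succeq\cdots$.

Let $\mathcal F_n$ be generated by this exploration up to level $n$. Then $h<n$ off $V_n$. By the strong Markov property, the conditional law of $h-n$ on $V_n$ given $\mathcal F_n$ is $P_{O_n}$. In particular, the components of $O_n$ evolve independently. We write $O_n(x)$ for the component containing $x$, and $V_n(x)$ for its vertex set.

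Let $R=R(x,O)$ be the conformal radius, seen from $x$, of the complement of the closed unit squares centered in $V^c$. Put $R:=0$ if $x\notin V$; otherwise $R\ge\frac12$. Koebe's theorem gives $O\succeq B(x,R/5)$ for large $R$. We abbreviate $R_n=R_n(x):=R(x,O_n)$.

The continuum counterpart of $V_n^c$ is the first passage set $\mathbb A_n$ of $\Phi^D$. Let $\rho_n(z)$ be the conformal radius of $D\setminus\mathbb A_n$ at $z$, set to zero outside this set. Put

$$S_n(z):=4\log\frac1{\rho_n(z)}-\alpha n,\qquad\mu_n(dz):=e^{\alpha n}\rho_n(z)^2dz.$$

We use three known facts.

- **(F1)** [ALS1] Let $A$ be a random closed set with $A\cup\partial D$ connected. Suppose that $\Phi^D=n-\nu+\Phi'$, where $\nu$ is a positive measure on $A$ and, given $(A,\nu)$, the field $\Phi'$ is a CGFF in $D\setminus A$. Then a.s. $A=\mathbb A_n$, and this set is a function of $\Phi^D$.
- **(F2)** [ALS1, APS] Given $\mathbb A_0,\dots,\mathbb A_k$, the variable $g\log(\rho_k(z)/\rho_{k+n}(z))$ has the law of the hitting time $\tau_n$ of level $n$ by standard Brownian motion.
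- **(F3)** [APS] If $D$ is bounded and simply connected, then $\mu_n(D)\to0$ a.s., and $S_n\mu_n\to Z^D$ weakly in probability.

Aru, Powell and Sepúlveda prove (F3) in the disc, building on a construction of Aïdékon. It transfers to $D$ by conformal mapping. The mean of the truncated martingale (4.8) below shows that no mass escapes to $\partial D$. Since $\mu_n(D)\ge c\sup_ze^{-S_n(z)}$ by Koebe's theorem, we also have

$$\inf_zS_n(z)\to\infty\quad\text{a.s.}\tag{3.4}$$

**Proposition 3.4.** *If $O^N$ converges to $D$, then $\big(h,(N^{-1}V_n^c)_{n\ge1}\big)$ converges in law to $\big(\Phi^D,(\mathbb A_n\cup D^c)_{n\ge1}\big)$. Jointly with this, $R_n(\lfloor Nz\rfloor)/N\to\rho_n(z)$ locally uniformly.*

*Proof.* We follow the argument given in [ALS2] for the real-valued field. Write $h=(n-\nu_N)+h'$, where $h':=(h-n)1_{V_n}$. The function $\nu_N$ is nonnegative, $\mathcal F_n$-measurable and zero on $V_n$. By (3.1), the fields $h$ and $h'$ are tight as distributions.

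Take a subsequential limit $(\Phi^D,A,\nu,\Phi')$ of $(h,N^{-1}V_n^c,\nu_N,h')$. Proposition 3.3, applied to the random admissible domains $O_n$, shows that $\Phi'$ is a CGFF off $A$ given $(A,\nu)$. Now apply (F1) in each component of $D$. The radii converge by the theorems of Carathéodory and Koebe. ∎

Hausdorff convergence does not exclude long thin tentacles of $V_n(x)$. To control them we use the *confinement events*

$$\Gamma_n:=\big\{V_n(x)\subset B(x,R_{n-1}/5),\ R_n\ge\delta_\star R_{n-1}>0\big\},$$

where $\delta_\star>0$ is chosen in the next proof. From now on, $\lambda>0$ and $p$ are always related by
$$p:=\lambda^2g/2.$$
Thus $\lambda=\alpha$ corresponds to $p=2$.

**Lemma 3.5.** *The following hold uniformly over admissible $O$ and $x\in V$.*

1. *As $R\to\infty$, $g\log(R/R_n)$ converges in law to $\tau_n$. Hence $E(R_n/R)^p\to e^{-\lambda n}$.*
2. *For large $R$ we have $P(\Gamma_1)\ge c$. For each $\lambda$ there are $\gamma\in(0,p)$ and $r_0<\infty$ such that*
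$$E\big[(R_n/R)^{p-\gamma};\ \Gamma_1^c\cap\dots\cap\Gamma_n^c,\ R_n\ge r_0\big]\le e^{-(\lambda+2\gamma)n},\qquad n\ge0.\tag{3.5}$$
3. *For each $\lambda$ and $\epsilon>0$ we have $E(R_n/R)^p\le Ce^{-(\lambda-\epsilon)n}$ for all $n$.*

*Proof.* Any sequence of domains with $R\to\infty$, centered at $x$, has a subsequence that converges at scale $R$. So (1) follows from Proposition 3.4 and (F2).

For (2), consider two events that are increasing in $\omega^1$:

- there is a circuit around $x$ in $B(x,R/6)\setminus B(x,R/(6A_0))$;
- the boundary is connected to $B(x,R/(6A_0))$.

Their probabilities are bounded below, by Proposition 3.1(1) with (C1), and by part (1), respectively. By positive association the same holds for their intersection. On the intersection the circuit lies in $V_1^c$, so $V_1(x)\subset B(x,R/5)$. By (1) we may now choose $\delta_\star$ so that $P(\Gamma_1)\ge c$.

It follows that $\limsup_{R\to\infty}E[(R_1/R)^p;\Gamma_1^c]\le e^{-\lambda}-c\delta_\star^p$. For small $\gamma$ this gives (3.5) with $n=1$. The general case follows by iteration.

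Finally, if $R\le r_0$ then $G_O(x,x)\le C$, and so

$$P(x\in V_n)\le2P(h_x\ge n)\le2e^{-cn^2}.\tag{3.6}$$

By (1), for $r_0$ large the process $e^{(\lambda-\epsilon)n}R_n^p$ is a supermartingale until $R_n<r_0$. Applying (3.6) from that time on proves (3). ∎

## 4. Convergence of the extremal process

### 4.1 The key proposition

For $t\in\mathbb Z$ define
$$I_t(O):=-\log P_O(\max|h|<t),\qquad I_t(r):=I_t(B_r),\qquad N_t:=\min\{r\in\mathbb N:I_t(r)>1\}.$$
Thus $N_t$ is the scale at which height $t$ first appears. For $t\le0$ we have $I_t=\infty$ and $N_t=1$.

The quantity $I_t(O)$ is increasing in $O$ and additive over components. Hence $N_t$ is finite, nondecreasing and unbounded. Symmetry and a packing of balls give

$$\tfrac12(1-e^{-I_t(O)})\le P_O(M\ge t)\le I_t(O),\qquad I_t(r)\le C(r/N_t)^2\quad(1\le r\le N_t-1).\tag{4.1}$$

Our main object is
$$q_t(x,O):=P_O(M\ge t,\ x\text{ is the maximizer on }V),\qquad b_t(r):=q_t(0,B_r).$$
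For every stopping time $\sigma\le t$ of the cascade, the Markov property gives

$$q_t(x,O)\le E\,q_{t-\sigma}\big(x,O_\sigma(x)\big),\tag{4.2}$$

where the integrand is zero if $x\notin V_\sigma$.

**Proposition 4.1.** *For each small $\epsilon>0$ there are $C<\infty$ and $\eta>0$ such that the following hold for all admissible $O$ and $x\in V$, with $R=R(x,O)$.*

1. *$C^{-1}e^{(\alpha/4-\epsilon)j}\le N_{t+j}/N_t\le Ce^{(\alpha/4+\epsilon)j}$ for all $t,j\ge0$.*
2. *$q_t(x,O)\le CR^{2-\epsilon}N_t^{\epsilon-4}$ for all $t\ge0$.*
3. *Let $\eta'>0$ and let $t$ be large, depending on $\eta'$. If $r,R\in[\eta'N_t,\eta N_t]$, then*
$$b_{t+j}(ar)=e^{\pm\epsilon}a^2e^{-\alpha j}b_t(r)\quad\big(j\in\{0,1\},\ a\in[\tfrac13,1]\big),\qquad q_t(x,O)\le e^\epsilon b_t(R).$$
*If also $V\subset B(x,\eta N_t)$, then $q_t(x,O)\ge e^{-\epsilon}b_t(R)$.*

We prove this in Sections 5 and 6. The rest of the present section derives Theorem 2.1 from it.

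### 4.2 Poisson approximation

Take any sequence $t\to\infty$. By parts (1) and (2) of the proposition, we may pass to a subsequence along which the limits

$$\nu_s:=\lim N_{t+s}/N_t,\qquad w_s(e^{-m}):=\lim N_t^2\,b_{t+s}(e^{-m}N_t)\tag{4.3}$$

exist for all $s,m\in\mathbb Z$. Interpolate $w_s(\rho)/\rho^2$ linearly between the points $e^{-m}$, and put $w_s(0):=0$. By part (2), $w_s$ is continuous and $w_s(\rho)=O(\rho)$ near zero.

By part (3), for every $\epsilon>0$ there is $\eta>0$ such that, for all $s$ and all $\rho\le\eta\nu_s$,

$$N_t^2b_{t+s}(\rho N_t)=e^{\pm\epsilon}w_s(\rho)+o(1),\qquad w_{s+j}(a\rho)=e^{\pm\epsilon}a^2e^{-\alpha j}w_s(\rho).\tag{4.4}$$

Here $j\in\{0,1\}$ and $a\in[\frac13,1]$. The term $o(1)$ vanishes as $t\to\infty$, uniformly in $\rho$ for fixed $s$.

Consider the field in lattice approximations, at scale $N_t$, of a bounded simply connected domain $D$. Parts (1) and (2) give

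$$\lim_{J\to\infty}\limsup_{t\to\infty}P(M\ge t+J)=0.\tag{4.5}$$

Define
$$W_n^t:=N_t^{-2}\sum_xw_{-n}\big(R_n(x)/N_t\big)\delta_{x/N_t},\qquad W_n(dz):=w_{-n}(\rho_n(z))\,dz.$$
By Proposition 3.4, $W_n^t$ converges in law to $W_n$, jointly in $n$ and with the field. We write $\approx$ between two quantities whose difference tends to zero in probability as $t\to\infty$ followed by $n\to\infty$.

We first show that the cascade eventually enters the range where (4.4) applies.

**Lemma 4.2.** *Almost surely, $\sup_z\rho_n(z)/\nu_{-n}\to0$.*

*Proof.* Fix $\eta>0$ and integers $J,n_1$, and let $t$ be large. Let $\mathcal B_n:=\{\max_xR_n(x)\ge\eta N_{t-n}\}$, and let $\sigma$ be the first $m$ with $\max_xR_m(x)\ge5N_{t+J-m}$. If $\sigma\le n_1$, then $O_\sigma$ contains a ball of radius $N_{t+J-\sigma}$. So (4.1) gives $P(\sigma\le n_1)\le4P(M\ge t+J)$.

By Proposition 4.1(1) there is $j=j(\eta,J)$ such that $\eta N_{t-n}\ge10N_{t+J-n-j}$ for all $n\le n_1$. On $\mathcal B_n$, pick a vertex with maximal $R_n$. By Lemma 3.5(1), it satisfies $R_{n+j}\ge R_n/2$ with conditional probability at least $c_j>0$. Thus
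$$c_jP(\mathcal B_n,\ \sigma>n)\le P(n<\sigma\le n+j).$$
Summing over $n$, we see that at least $K$ of the events $\mathcal B_0,\dots,\mathcal B_{n_1}$ occur with probability at most $4P(M\ge t+J)+j/(c_jK)$.

Let $t,n_1,K,J\to\infty$ in this order. By (4.5), a.s. only finitely many $n$ satisfy $\sup\rho_n>2\eta\nu_{-n}$. ∎

Call $x\in V_n$ *bad* if $V_n(x)\not\subset B(x,\eta N_{t-n})$.

**Lemma 4.3.** *The variables $W_n(D)$ are tight. For each $\eta>0$, the $W_n^t$-mass of the bad vertices is $\approx0$.*

*Proof.* Fix $J$ and a small $\eta$. By Lemma 4.2 we may assume that $\max_xR_n(x)\le\eta N_{t-n}$. The vertices with $R_n(x)<\eta'N_t$ carry mass at most $C_n\eta'$.

Among the other vertices, Vitali's lemma provides points $x_i$, with radii $r_i:=R_n(x_i)$, such that the balls of radius $r_i/50$ around them are disjoint and the balls of radius $r_i/10$ cover. On the latter balls $R_n$ is comparable with $r_i$. We bound $I_{t+J-n}(r_i/100)$ from below by summing $q_{t+J-n}$ over the inner half of the ball. Proposition 4.1(3) and (4.4) then give
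$$I_{t+J-n}(O_n)\ge\sum_iI_{t+J-n}(r_i/100)\ge c_J\big(W_n^t(\mathbb C)-C_n\eta'\big)-o(1).$$
By (4.1), the left side exceeds one with probability at most $4P(M\ge t+J)$. Tightness now follows from (4.5).

For the second claim we may take $\eta$ as small as we like. Fix $j$. By Lemma 4.2, the event $\max_xR_{n-j}(x)\le\eta N_{t-n}$ has probability tending to one. On this event, a bad vertex satisfies none of $\Gamma_{n-j+1},\dots,\Gamma_n$. Let $\gamma$ be as in (3.5) with $\lambda=\alpha$. Iterating (4.4) gives
$$w_{-n}(R_n/N_t)\le Ce^{(\alpha+\gamma)j}(R_n/R_{n-j})^{2-\gamma}\,w_{-n+j}(R_{n-j}/N_t).$$
The vertices with $R_n<r_0$ carry mass $o(1)$. So by (3.5), the conditional expectation of the bad mass given $\mathcal F_{n-j}$ is at most $Ce^{-\gamma j}W^t_{n-j}(\mathbb C)+o(1)$. Since $j$ is arbitrary, tightness completes the proof. ∎

Let $\xi_n$ be the point process with one atom $(x/N_t,h_x-t)$ for each component of $V_n$, where $x$ is the maximizer on that component.

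**Proposition 4.4.** *Let $\psi\colon\mathbb C\times\mathbb Z\to[0,\infty]$ be continuous, zero for $k<k_0$, and independent of $k$ for $k\ge k_1$. Then*

$$E\big(e^{-\langle\xi_n,\psi\rangle}\,\big|\,\mathcal F_n\big)\approx\exp\Big\{-\int(1-e^{-\psi})\,d(W_n^t\otimes\vartheta)\Big\}.\tag{4.6}$$

*Moreover, with probability tending to one, every component of $V_n$ on which $h$ reaches $t+k_0$ has diameter at most $N_{t-n}$.*

*Proof.* Fix $k$ and compare
$$N_t^2\,q_{t+k-n}(x,O_n(x))\quad\text{with}\quad e^{-\alpha k}w_{-n}(R_n(x)/N_t).$$
Both are at most $C_n\eta'$ if $R_n(x)<\eta'N_t$. For the other vertices, use Lemma 4.2, Proposition 4.1(3) and (4.4). Up to a factor close to one and an error $o(1)$, the two quantities agree if $x$ is not bad, and the first is at most the second if $x$ is bad. By Lemma 4.3,
$$\sum_xq_{t+k-n}(x,O_n(x))\,\delta_{x/N_t}\approx e^{-\alpha k}W_n^t$$
in total variation, and the bad vertices contribute $\approx0$. The latter fact proves the claim about diameters.

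By conditional independence, the left side of (4.6) is a product $\prod_i(1-a_i)$ over the components. Summation by parts writes $\sum_ia_i$ as a finite combination of integrals against the measures just considered. Hence $\sum_ia_i$ is $\approx$ the integral in (4.6), which is tight.

A component containing a vertex that is not bad has $a_i\le C\eta^2$, by (4.1). The remaining components contribute $\approx0$. Thus $\sum_ia_i^2\approx0$, and (4.6) follows. ∎

### 4.3 Identification of the intensity

The functions $w_s$ are so far unknown. We determine their asymptotics by considering discs. Passing from a multiplicative martingale to a slowly varying function is familiar from the theory of branching random walks; see, e.g., [BK].

**Proposition 4.5.** *There is $\kappa\in(0,\infty)$, depending only on the subsequence in (4.3), such that $W_n\to\kappa Z^D$ weakly in probability for every $D$.*

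*Proof. STEP 1: Convergence of the total mass.* The variables $Y_n^t:=P(M<t\,|\,\mathcal F_n)$ form a bounded martingale in $n$. By (4.6), $Y_n^t\approx e^{-W_n^t(\mathbb C)}$. Along a further subsequence, $E(Y_n^t)^2$ converges to a bounded increasing sequence in $n$. Martingale increments are orthogonal, so $e^{-W_n(D)}$ is Cauchy in $L^2$. By Lemma 4.3, $W_n(D)$ converges in probability to a finite limit. Let $W$ be this limit for the unit disc $\mathbb D$.

*STEP 2: Reduction to one variable.* The continuum cascade is scale invariant. So by (4.4) and Lemma 4.2, the limit for the disc $a\mathbb D$ has the law of $a^4W$. Hence (4.6) gives
$$\lim_tP_{B_{aN_t}}(M\ge t+s)=E\big(1-\exp\{-a^4e^{-\alpha s}W\}\big).$$
The probability on the left also equals $\sum_xq_{t+s}(x,B_{aN_t})$. Since $\int_{\mathbb D}(1-|z|^2)^2dz=\pi/3$, Proposition 4.1(3) shows that its limit is $(\frac\pi3+o(1))a^2w_s(a)$ as $a/\nu_s\to0$, uniformly in $s$.

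Define the nondecreasing function
$$\ell(y):=\tfrac3\pi\,e^y\,E\big(1-\exp\{-e^{-y}W\}\big).$$
We have shown that $w_s(a)=(1+o(1))\,a^2e^{-\alpha s}\ell(\alpha s-4\log a)$. By Lemma 4.2, for every $D$,

$$W_n(dz)=(1+o(1))\,\ell(S_n(z))\,\mu_n(dz)\quad\text{a.s., uniformly in }z.\tag{4.7}$$

In view of (F3) and (3.4), it remains to prove that $\ell(y)\sim\kappa y$ as $y\to\infty$.

*STEP 3: An averaging property.* Take $D=\mathbb D$. Under the weight $\mu_n(dz)$, the sequence $S_n(z)$ is a random walk, by (F2). Its steps have the law of $\alpha^2\tau-\alpha$, where $\tau$ is the hitting time of 1 by Brownian motion with drift $\alpha$. They have mean zero and variance $\alpha$.

Let $H$ be the positive harmonic function of this walk killed below zero, normalized so that $H(y)\sim y$. For $b\ge0$,

$$Z_n^b(dz):=H(S_n+b)\,1_{\{\min_{k\le n}S_k\ge-b\}}\,\mu_n(dz)\tag{4.8}$$

is a martingale. Write $Z^b$ for the limit of its total mass. Under the corresponding Doob transform, and from any starting point, $S_n/\sqrt n$ converges in law to a variable $\zeta>0$ with density proportional to $y^2e^{-y^2/2\alpha}$; see [CC].

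Consider functions $F_n\colon\mathbb R\to[0,K]$, defined along some sequence of $n$. Suppose that, for a.e. $y>0$, we have $F_n(y_n)\to F(y)$ whenever $y_n\to y$. We claim:

$$\text{if }\int F_n(S_n/\sqrt n)\,S_n\,d\mu_n\text{ converges in probability, its limit is }EF(\zeta)\,Z^{\mathbb D}(\mathbb D).\tag{4.9}$$

We may assume that the convergence is almost sure. Put $U_n:=\int F_n(S_n/\sqrt n)\,dZ_n^b$. By dominated convergence,
$$E(U_n\,|\,\mathbb A_0,\dots,\mathbb A_k)\to EF(\zeta)\,Z_k^b(\mathbb D).$$
Fatou's lemma, followed by $k\to\infty$, gives $\liminf U_n\le EF(\zeta)Z^b$. The same argument for $K-F_n$ gives $\limsup U_n\ge EF(\zeta)Z^b$.

On the event $\{\inf_{n,z}S_n(z)\ge-b\}$, (3.4) and (F3) show that $Z^b=Z^{\mathbb D}(\mathbb D)$ and that $U_n$ converges to the limit in (4.9). These events exhaust the probability space as $b\to\infty$, which proves the claim.

*STEP 4: Linear growth.* Suppose that $\ell(\sqrt n)/\sqrt n\to\infty$ along a sequence, and take $F_n:=1_{[1,2]}$. By monotonicity and (4.7), the integral in (4.9) is at most $(2+o(1))W_n(\mathbb D)\sqrt n/\ell(\sqrt n)$. This tends to zero, contradicting (4.9). Hence $\ell(y)\le Cy$ for $y\ge1$.

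By Helly's theorem, every sequence of $n$ has a subsequence along which $\ell(y\sqrt n)/\sqrt n$ converges to a monotone function $\ell_\infty(y)$ at its continuity points. Fix $a>0$. Apply (4.9) along $n':=\lfloor an\rfloor$ to
$$F_{n'}(y):=\frac{\ell(y\sqrt{n'})}{y\sqrt{n'}}\,1_{\{y\sqrt{n'}\ge1\}}.$$
This gives
$$W=Z^{\mathbb D}(\mathbb D)\ E\,\frac{\ell_\infty(\sqrt a\,\zeta)}{\sqrt a\,\zeta}.$$
So the expectation is a constant $\kappa$ that depends neither on $a$ nor on the chosen sequence of $n$. Uniqueness of Laplace transforms in the variable $y^2$ forces $\ell_\infty(y)=\kappa y$. Therefore $\ell(y)/y\to\kappa$.

Finally, $\kappa>0$ because $P_{B_{N_t}}(M\ge t)\ge\frac14$ by (4.1). ∎

### 4.4 Proof of Theorem 2.1

We first remove the dependence on the subsequence. For $t\ge1$ define $\kappa_t$ and $\hat N_t$ by
$$P_{B_{N_t}}(M<t)=E\,e^{-\kappa_tZ^{\mathbb D}(\mathbb D)},\qquad\hat N_t:=\kappa_t^{-1/4}N_t.$$
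Along any subsequence as in (4.3) we have $\kappa_t\to\kappa$. In particular, $\hat N_t$ is comparable with $N_t$.

Now let $h$ have law $P_{D_N}$, and let $N,t\to\infty$ with $N/\hat N_t\to a\in(0,\infty)$. Along a subsequence as in (4.3), the sets $D_N$ approximate $a\kappa^{-1/4}D$ at scale $N_t$. Dilating the domain by a factor multiplies the LQG measure by the fourth power of that factor. So after positions are rescaled by $N$, Propositions 4.4 and 4.5 show that $\xi_n$ converges in law to

$$\mathrm{PPP}(a^4Z^D\otimes\vartheta).\tag{4.10}$$

This convergence is joint with that of $h$. Indeed, (3.1) and Lemma 4.2 show that $\langle h,f\rangle\approx E(\langle h,f\rangle|\mathcal F_n)$, and (4.6) holds conditionally on $\mathcal F_n$.

Fix $k_0$, and consider the components of $V_n$ on which $h$ reaches $t+k_0$. By Proposition 4.4, their diameters are less than $\delta N$ with probability tending to one. Since $Z^D$ is non-atomic, their maximizers are more than $3\delta N$ apart with probability tending to one as $\delta\downarrow0$. On these two events, the atoms of $\xi_n$ of height at least $k_0$ are exactly the $\delta N$-local maxima of height at least $t+k_0$. So the process of local maxima, centered by $t$, also converges to (4.10). This limit does not depend on the subsequence.

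Let $a$ be a limit point of $\hat N_{t+1}/\hat N_t$. Apply the result to the ball of radius $\hat N_{t+1}$, with the two centerings $t$ and $t+1$. This gives
$$E\,e^{-a^4e^{-\alpha}Z^{\mathbb D}(\mathbb D)}=E\,e^{-Z^{\mathbb D}(\mathbb D)}.$$
Thus $\hat N_{t+1}/\hat N_t\to e^{\alpha/4}$.

For large $N$, define $m_N$ by linear interpolation in $\log N$ between the values $m_{\hat N_t}:=t$. Since $4/\alpha=2\sqrt g$, this sequence has the stated growth. If $t=\lfloor m_N\rfloor$ and $m_N-t\to\theta$, then $(N/\hat N_t)^4\to e^{\alpha\theta}$. So (4.10) is the limit claimed. ∎

## 5. Exponential tilts

We turn to the ingredients of Proposition 4.1. For $\lambda>0$ put
$$\Lambda(x,O):=E_Oe^{\lambda h_x},\qquad\Lambda(r):=\Lambda(0,B_r),\qquad dP_O^\lambda:=\frac{e^{\lambda h_x}}{\Lambda(x,O)}\,dP_O.$$
Note that $\Lambda(x,O)\ge1$, with equality if $x\notin V$. The two results of this section are as follows.

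**Proposition 5.1.** *The function $\Lambda(r)$ is regularly varying with index $p$. Uniformly over admissible $O$, we have $\Lambda(x,O)/\Lambda(R)\to1$ as $R\to\infty$.*

**Proposition 5.2.** *Let $\lambda<\alpha$ and $\epsilon>0$. There is $\eta>0$ such that $P_O^\lambda(\max|h|\ge t)\le\epsilon$ whenever $V$ lies in a ball $B(y,r)$ with $1\le r\le\eta N_t$.*

### 5.1 Exponential moments

The main point of Proposition 5.1 is that the microscopic shape of the domain is forgotten. This comes from a coupling.

**Lemma 5.3.** *There are $n\ge1$ and $c>0$ with the following property. If $O,O'$ are admissible, $R\to\infty$ and $R'/R\to1$, then the two cascades can be coupled so that $P(O_n(x)=O_n'(x))\ge c$ and $R_n'/R_n\to1$ in probability.*

*Proof.* Apply Lemma 3.2 with $r=R/6$. On $K=B(x,\delta r)$, both laws are at least a constant times the restriction of $P_{B(x,r)}$. Under the latter law, Proposition 3.1(1) gives a circuit open at level $n$ in $K\setminus B(x,\delta r/A_0)$, with probability bounded below uniformly in $n$.

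So we can couple the two extended fields so that, with probability at least $2c$, they agree on $K$ and have such a circuit. The constant $c$ does not depend on $n$.

By Lemma 3.5(1), for large $n$ both $V_n^c$ and $(V'_n)^c$ meet $B(x,\delta r/A_0)$ with probability at least $1-c$. If all these events occur, both explorations contain the circuit and agree inside it. Hence $O_n(x)=O_n'(x)$.

The variables $R_n/R$ and $R_n'/R$ have the same limit law, and they are equal when the components agree. So their laws restricted to the complementary event have the same subsequential limits. We recouple on that event to make $R_n'/R_n\to1$. ∎

*Proof of Proposition 5.1.* The Markov property gives

$$0\le\Lambda(x,O)-e^{\lambda n}E\big[\Lambda(x,O_n);x\in V_n\big]\le e^{\lambda n}.\tag{5.1}$$

*STEP 1: Growth.* Put $k:=n/(\lambda g)$. For each fixed $C$ we have $P(\tau_n\le gk-C)=e^{-pk+o(k)}$ as $n\to\infty$. So for $\epsilon>0$, $n$ large and then $r$ large, Lemma 3.5(1) yields

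$$P_{B_r}\big(O_n\succeq B(x,re^{-k})\big)\ge e^{-(p+\epsilon)k},\qquad x\in B_{r/2}.\tag{5.2}$$

Since $\lambda n=2pk$, (5.1) gives $\Lambda(r)\ge e^{(p-\epsilon)k}\Lambda(re^{-k})$. By iteration and monotonicity,

$$\Lambda(s)\le C_\epsilon(s/r)^{p-\epsilon}\Lambda(r),\qquad\tfrac1{10}\le s\le r.\tag{5.3}$$

*STEP 2: Comparability.* Let $\gamma$ and $r_0$ be as in (3.5), and suppose that $R\ge r_0$. Let $\sigma$ be the first $n\ge1$ such that $\Gamma_n$ occurs or $R_n<r_0$. In the first case $\Lambda(x,O_\sigma)\le\Lambda(R_{\sigma-1}/5)$. In the second case $\Lambda(x,O_\sigma)\le C$, by (3.1). So (5.3) and (3.5) give
$$\Lambda(x,O)\le E\big[e^{\lambda\sigma}\Lambda(x,O_\sigma)\big]\le C\Lambda(R/5)\sum_{n\ge1}e^{\lambda n}E\big[(R_{n-1}/R)^{p-\gamma};\sigma\ge n\big]\le C\Lambda(R/5).$$
Monotonicity gives $\Lambda(x,O)\ge\Lambda(R/5)$. Taking $O$ to be a ball shows that $\Lambda(2r)\le C\Lambda(r)$. Hence $\Lambda(x,O)$ is comparable with $\Lambda(R)$.

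*STEP 3: Independence of the shape.* Let $O,O'$ and $n$ be as in Lemma 5.3. By that lemma and Lemma 3.5(1), for small $\epsilon$ we have
$$\limsup\ e^{\lambda n}E\big[(R_n/R)^{p-\epsilon};\,O_n(x)\ne O_n'(x)\big]\le1-c,$$
and the same bound holds for $R_n'/R'$. Since $R_n'/R_n\to1$, the coupling can be repeated any fixed number $i$ of times. Once the components agree, we keep them equal.

Apply (5.1) at generation $in$ to both domains, and use Steps 1 and 2. This gives
$$\limsup\frac{|\Lambda(x,O)-\Lambda(x,O')|}{\Lambda(R)}\le C(1-c)^i.$$
Letting $i\to\infty$ proves that $\Lambda(x,O)\sim\Lambda(R)$. It also shows that $\Lambda(r')\sim\Lambda(r)$ when $r'\sim r$.

*STEP 4: Regular variation.* By the above, every sequence $r\to\infty$ has a subsequence along which $e^{-py}\Lambda(re^y)/\Lambda(r)$ converges locally uniformly to a positive continuous function $\chi(y)$. By (5.1),
$$\chi(y)=E\big[e^{\lambda-\lambda^2\tau_1/2}\,\chi(y-\tau_1/g)\big].$$
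This is a convolution equation for a probability density on $(0,\infty)$. By Deny's theorem [De], its positive solutions are mixtures of its exponential solutions. The only exponential solutions are the constants, so $\chi\equiv1$. ∎

### 5.2 Subcritical tilts and the maximum

We need a comparison between different heights and scales.

**Lemma 5.4.** *Let $\lambda,\epsilon>0$, let $n$ be large and put $k:=n/(\lambda g)$. There are $\delta\in(0,1)$ and $r_0$ such that, for all $t$ and all $r\ge r_0$,*
$$I_t(r)\le\delta\quad\Longrightarrow\quad I_{t-n}(re^{-k})\le e^{(p-2+\epsilon)k}I_t(r).$$

*Proof.* Place $K\ge ce^{2k}$ disjoint, non-adjacent balls of radius $re^{-k}$ in $B_{r/2}$, with $K$ independent of $r$. Let $\mathcal K$ be the number of them that are $\preceq O_n$, and put $I':=I_{t-n}(re^{-k})$. By (4.1) and concavity,
$$I_t(r)\ge P_{B_r}(M\ge t)\ge\tfrac12E\big(1-e^{-\mathcal KI'}\big)\ge\frac{E\mathcal K}{2K}\big(1-e^{-KI'}\big).$$
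By (5.2), $E\mathcal K\ge Ke^{-(p+\epsilon/2)k}$. For small $\delta$ the display therefore forces $KI'\le1$. It then gives $I_t(r)\ge\frac14I'E\mathcal K$, which implies the claim. ∎

Let $a>\alpha/4$. Choose $\lambda<\alpha$ with $1/(\lambda g)<a$. Then $p<2$, so the factor in the lemma can be made at most $\frac12$. By iteration and monotonicity, there are $\delta,c,n_0,r_0$ such that

$$I_t(r)\le\delta,\quad n\ge n_0,\quad re^{-an}\ge r_0\quad\Longrightarrow\quad I_{t-n}(re^{-an})\le e^{-cn}.\tag{5.4}$$

Take $r$ to be a small multiple of $N_t$. Using (4.1) and $N_{t-n}\ge1$, we get

$$N_t\le C_a\,e^{an}N_{t-n},\qquad n\ge0.\tag{5.5}$$

This is the upper bound in Proposition 4.1(1).

*Proof of Proposition 5.2.* Under $P^\lambda_O$ the law of $|h|$ is tilted by the single-site weight $\cosh(\lambda h_x)$. It is therefore still increasing in $O$, and we may take $O=B_r$. By the FKG inequality, $P^\lambda(\min h\le-t)\le P(\min h\le-t)\le C\eta^2$. It remains to bound $P^\lambda(M\ge t)$.

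Under $P^\lambda$, the sequence $O_n(x)$ is a Markov chain. On $\{x\in V_1\}$, its transition law has density $e^\lambda\Lambda(x,O_1)/\Lambda(x,O)\le e^\lambda$ with respect to the untilted one. By Proposition 5.1, as $R\to\infty$ the variable $g\log(R/R_1)$ converges to the hitting time of 1 by Brownian motion with drift $\lambda$. This time has mean $1/\lambda$.

Choose $\alpha/4<a<a'<1/(\lambda g)$. For small $\beta>0$ and large $R$ we then have
$$E^\lambda(R_1/R)^\beta\le e^{-\beta a'},\qquad P^\lambda(\Gamma_1)\ge c.$$
For bounded $R$, (3.6) gives $P^\lambda(x\in V_j)\le2e^{\lambda j-cj^2}$. As in Lemma 3.5(3), it follows that $E^\lambda R_n^\beta\le Cr^\beta e^{-\beta a'n}$.

Let $r_0$ be as in (5.4). Fix $\upsilon\in(a/a',1)$ and put $m:=\lfloor\upsilon n\rfloor$. By the preceding bounds, the following two statements hold outside an event of $P^\lambda$-probability $Ce^{-cn}$:

- $R_m\le re^{-an}/(2r_0)$;
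- either $x\notin V_n$, or one of $\Gamma_{m+1},\dots,\Gamma_n$ occurs.

For the second statement, distinguish whether the radius remains large during the first half of these steps. If both statements hold and $x\in V_n$, then $re^{-an}\ge r_0$ and $V_n(x)\subset B(x,re^{-an})$.

Let $\mathcal E_n$ be the event that $h$ reaches $t$ on $V_n(x)\setminus V_{n+1}(x)$. It is determined by $\mathcal F_{n+1}$ and the field off $V_{n+1}(x)$. The bound on the transition density therefore gives
$$P^\lambda(\mathcal E_n)\le e^{\lambda(n+1)}P(M\ge t)\le Ce^{\lambda n}\eta^2.$$
Using the same bound only in the last step, together with (5.4), we get for small $\eta$ and $n\ge n_0$
$$P^\lambda(\mathcal E_n)\le e^\lambda E^\lambda\big[1\wedge I_{t-n}(O_n(x));\,x\in V_n\big]\le Ce^{-cn}.$$
Since $\{M\ge t\}=\bigcup_n\mathcal E_n$, the claim follows by summing the smaller of the two bounds and letting $\eta\downarrow0$. ∎

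## 6. The law of the maximizer

### 6.1 Three exact inequalities

The next lemma is the core of the proof. Its first part is a variant of Sheffield's log-concavity theorem for height functions [S, Section 8.2].

**Lemma 6.1.** *Let $O'\preceq O$, $x\in V'$, $t\ge1$ and $\lambda>0$. The sequence $t\mapsto q_t(x,O)$ is log-concave, and*

$$P_O^\lambda(M<t)\ q_{t+1}(x,O)\le e^{-\lambda}q_t(x,O),\tag{6.1}$$

$$\big(1-2I_t(O)\big)\,P_O^\lambda(\max|h|<t)\ \frac{q_t(x,O')}{\Lambda(x,O')}\le\frac{q_t(x,O)}{\Lambda(x,O)}.\tag{6.2}$$

*Proof.* Let $\chi_y:=1$ if $y$ precedes $x$ lexicographically, and $\chi_y:=0$ otherwise. The event that $x$ is the maximizer is
$$\mathcal C:=\{h_y\le h_x-\chi_y\text{ for all }y\in V\}.$$
This set is closed under $\vee$, $\wedge$ and global shifts. Put $\pi_s:=P_O(\mathcal C,h_x=s)$, so that $q_t=\sum_{s\ge t}\pi_s$.

Let $\mathcal X$ be the set of configurations in $\mathcal C$ with $h_x=s$ and boundary value $-1$. By shift invariance its normalized weight is $\pi_{s+1}$. We apply (3.3) to $\mathcal X$ and to two different sets with boundary value zero.

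First take $\mathcal Y:=\{\mathcal C,h_x=s-1\}$. This gives $\pi_{s+1}\pi_{s-1}\le\pi_s^2$. Tail sums of a log-concave sequence are log-concave, which proves the first claim.

Next take $\mathcal Y:=\{h_x=k,\ M<s\}$. Elements of $\mathcal X\vee\mathcal Y$ lie in $\mathcal C$, have $h_x=s$, and have boundary value $0$. Elements of $\mathcal X\wedge\mathcal Y$ have $h_x=k$ and boundary value $-1$. Therefore
$$\pi_{s+1}\,P_O(h_x=k,\ M<s)\le\pi_s\,P_O(h_x=k+1).$$
Multiply by $e^{\lambda k}$, sum over $k$, and then sum over $s\ge t$. This is (6.1).

For (6.2) we apply (3.3) to the laws of $|h|$. Let $\bar\pi_s(O)$ be the probability of
$$\bar{\mathcal X}:=\{|h_x|=s,\ |h_y|\le s-\chi_y\text{ for all }y\}.$$
Use $\bar{\mathcal X}$ in $O'$ and $\{|h_x|=k,\ \max|h|<s\}$ in $O$. This gives
$$\bar\pi_s(O')\,P_O\big(|h_x|=k,\ \max|h|<s\big)\le P_{O'}(|h_x|=k)\,\bar\pi_s(O).$$
Multiplying by $\cosh(\lambda k)$ and summing over $k$ yields

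$$P_O^\lambda(\max|h|<s)\,\frac{\bar\pi_s(O')}{\Lambda(x,O')}\le\frac{\bar\pi_s(O)}{\Lambda(x,O)}.\tag{6.3}$$

It remains to compare $\bar\pi_s$ with $\pi_s$. By symmetry, in any domain,
$$2\pi_s-2P(\mathcal C,\ h_x=s,\ \min h\le-s)\le\bar\pi_s\le2\pi_s.$$
One more use of (3.3), for the heights, gives
$$P(\mathcal C,\ h_x=s,\ \min h\le-s)\,P(M<s)\le\pi_s\,P(\min h\le-s).$$
By (4.1), it follows that $\bar\pi_s(O')\ge2(1-2I_t(O))\pi_s(O')$ for $s\ge t$. Insert these bounds in (6.3) and sum over $s\ge t$. ∎

By Proposition 5.2, the prefactors in (6.1) and (6.2) are close to one in small domains. More precisely, for each $\lambda<\alpha$ and $\epsilon>0$ there is $\eta>0$ such that

$$q_{t+1}(x,O)\le e^{\epsilon-\lambda}q_t(x,O),\qquad q_t(x,O')\le e^\epsilon\,\frac{\Lambda(x,O')}{\Lambda(x,O)}\,q_t(x,O)\tag{6.4}$$

whenever $O'\preceq O$ and $V$ lies in a ball of radius $r\in[1,\eta N_t]$.

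### 6.2 A priori bounds

*Proof of Proposition 4.1(2).* Put $A:=1/\delta_\star$, and suppose first that $V\subset B(x,AR)$. Choose $\lambda<\alpha$ with $p>2-\epsilon$, and let $\eta$ be as in (6.4).

If $AR\le\eta N_t/2$, compare $O$ with the balls $B(y,\eta N_t)$ for $|y-x|<\eta N_t/2$. By (6.4), Proposition 5.1 and (5.3),
$$q_t(x,O)\le C(R/N_t)^{2-\epsilon}\,q_t(x-y,B_{\eta N_t}).$$
The last factor sums to at most one over $y$. Averaging over $y$ gives the claim.

If $AR>\eta N_t/2$, it suffices to show that $q_t(x,O)\le CR^{-2}$, and we may assume that $R$ is large. Apply Lemma 3.2 with $r=R/5$ and with $B(y,2AR)$, where $|y-x|<R$, as the larger domain. It gives
$$q_t(x,O)\le C\,P_{B_{2AR}}\big(x-y\text{ is the maximizer on }B(x-y,\delta r)\big).$$
Vertices with this property are at least $\delta r$ apart. So the probabilities on the right have a bounded sum over $y$, and averaging again gives the claim.

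Now let $O$ be arbitrary. Take $\gamma,r_0$ from (3.5) with $\lambda=\alpha$, and assume that $\epsilon\le\gamma$. Let $\sigma$ be the first $n$ such that $\Gamma_n$ occurs, or $R_n<r_0$, or $n=t$. In each case
$$q_{t-\sigma}(x,O_\sigma(x))\le CR_\sigma^{2-\epsilon}N_{t-\sigma}^{\epsilon-4}.$$
The first case was just treated. The second follows from (3.6), since $N_s\le Ce^{Cs}$ by (5.5). The third is trivial.

By (5.5) with $a=\alpha/(4-\epsilon)$, we have $N_{t-n}^{\epsilon-4}\le Ce^{\alpha n}N_t^{\epsilon-4}$. So (4.2) gives
$$q_t(x,O)\le CR^{2-\epsilon}N_t^{\epsilon-4}\Big(1+\sum_{n\ge1}e^{\alpha n}E\big[(R_{n-1}/R)^{2-\epsilon};\sigma\ge n\big]\Big).$$
The sum is bounded, by (3.5). ∎

*Proof of Proposition 4.1(1).* The upper bound is (5.5). For the lower bound, consider the field in the ball of radius $N_{t+j}$. By (4.1), (4.2), part (2) and Lemma 3.5(3),
$$\tfrac14\le P(M\ge t+j)\le CN_t^{\epsilon-4}\sum_xE\,R_j(x)^{2-\epsilon}\le C\,(N_{t+j}/N_t)^{4-\epsilon}e^{-(\alpha-\epsilon')j}.$$
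Here $\epsilon'\to0$ as $\epsilon\to0$, and the claim follows. ∎

### 6.3 Ratio asymptotics

The inequalities (6.4) are one-sided. To show that they are nearly sharp, we need only a crude lower bound.

**Lemma 6.2.** *There is $\eta_0>0$ such that, if $t\to\infty$ and $r/N_t\to\rho\in(0,\eta_0)$, then*

$$\liminf N_t^2\,b_{t+j}(r)\ge c_\epsilon\,\rho^{2+\epsilon}e^{-(\alpha+\epsilon)j}\qquad(\epsilon>0,\ j\ge0),\tag{6.5}$$

$$\liminf b_{t+1}(r)/b_t(r)\ge e^{-\alpha}.\tag{6.6}$$

*Proof.* Use Lemma 5.4 with some $\lambda>\alpha$ and a tolerance $\epsilon'$ much smaller than $\lambda-\alpha$. Note that $\alpha n/4=k\lambda/\alpha$. So by Proposition 4.1(1) there is an integer $i\ge0$ with
$$ik\,\big(\lambda/\alpha-1-\epsilon'\big)\le\log(1/\rho)+\alpha j/4+C$$
such that $\frac12re^{-ik}\ge N_{t+j-in}$ for large $t$. Then $I_{t+j-in}(\frac12re^{-ik})>1$. It follows that
$$I_{t+j}(r/2)\ge\delta e^{-(p-2+\epsilon')ik},$$
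since otherwise $i$ applications of Lemma 5.4 would give a contradiction.

We have $(p-2)/(\lambda/\alpha-1)=2(1+\lambda/\alpha)$, which tends to $4$ as $\lambda\downarrow\alpha$. Hence
$$I_{t+j}(r/2)\ge c_\epsilon\rho^{4+\epsilon}e^{-(\alpha+\epsilon)j}.$$
For $x\in B_{r/2}$, the second inequality in (6.4) gives $q_{t+j}(x,B_{r/2})\le2b_{t+j}(r)$, provided that $\eta_0$ is small. Summing over $x$ and using (4.1) proves (6.5).

By log-concavity, $b_{t+j}(r)\le b_t(r)\big(b_{t+1}(r)/b_t(r)\big)^j$. By Proposition 4.1(2), $N_t^2b_t(r)$ is bounded. So (6.6) follows from (6.5) by letting $j\to\infty$ and then $\epsilon\downarrow0$. ∎

*Proof of Proposition 4.1(3).* By compactness, it suffices to consider $t\to\infty$ with $R/N_t\to\rho$, followed by $\rho\downarrow0$. We write $o(1)$ for terms that vanish in this limit, uniformly in $O$, and we use the same convention for $r$.

The first inequality in (6.4), with $\lambda\uparrow\alpha$, and (6.6) give
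$$b_{t+1}(r)=(e^{-\alpha}+o(1))\,b_t(r).$$
The main remaining step is to prove that, for all admissible $O$,

$$q_t(x,O)\le(25+o(1))\,b_t(R/5).\tag{6.7}$$

Let $\sigma$ be the first $n\ge1$ for which $\Gamma_n$ occurs, and put $J_\rho:=\lfloor\alpha^{-1}\log(1/\rho)\rfloor$. By (5.5), $R/N_{t-n}\le C\rho^{1/2}$ for all $n\le J_\rho$. So (6.4) and (6.6) apply at all these heights $t-n$. We use (4.2) at time $\sigma\wedge J_\rho$, and we take $\gamma,r_0$ from (3.5) with $\lambda=\alpha$. For fixed $\rho$, the events $R_n<r_0$ contribute nothing as $t\to\infty$.

On $\{\sigma>J_\rho\}$ we use part (2), (5.5) and (3.5). This event contributes at most
$$CN_t^{-2}\rho^{2-\epsilon}e^{-2\gamma J_\rho}\le CN_t^{-2}\rho^{2-\epsilon+2\gamma/\alpha}.$$
For small $\epsilon$, this is $o(1)\,b_t(R/5)$ by (6.5).

On $\{\sigma=n\}$ with $n\le J_\rho$, we have $O_n(x)\preceq B(x,R/5)$. Fix $\lambda<\alpha$ with $p>2-\gamma$. By (6.4) and (6.6),
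$$q_{t-n}(x,O_n(x))\le(1+o(1))\,\frac{\Lambda(x,O_n)}{\Lambda(R/5)}\,e^{\alpha n}\,b_t(R/5).$$
No error accumulates with $n$, because (6.6) has no error term at fixed $\rho$. By Proposition 5.1, these events together contribute at most $b_t(R/5)$ times
$$5^p\sum_{n\le J_\rho}e^{\alpha n}E\big[(R_n/R)^p;\sigma=n\big]+o(1).$$

Fix $J$. By (3.5), the terms with $n>J$ sum to at most $Ce^{-2\gamma J}$, where $C$ does not depend on $\lambda$. By Lemma 3.5(1), $e^{\lambda n}(R_n/R)^p$ is a martingale for $n\le J$, up to errors that vanish as $t\to\infty$. So the terms with $n\le J$ sum to at most $e^{(\alpha-\lambda)J}+o(1)$. Letting $\lambda\uparrow\alpha$ and then $J\to\infty$ proves (6.7).

To finish, the second inequality in (6.4), with $\lambda\uparrow\alpha$, gives $b_t(ar)\le(a^2+o(1))b_t(r)$ uniformly for $a\in[\frac16,1]$. Combining this with (6.7) for $O=B_r$, we get
$$b_t(ar)=(a^2+o(1))\,b_t(r),\qquad a\in[\tfrac13,1].$$
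Thus (6.7) reads $q_t(x,O)\le(1+o(1))b_t(R)$. If $V\subset B(x,\eta N_t)$ with $\eta$ small, the matching lower bound follows from (6.4) with $O'=B(x,R/5)$ and from Proposition 5.1. ∎

## 7. Circuits and zero boundary conditions

It remains to prove Propositions 3.1 and 3.3. We first obtain a lower bound on fluctuations with a non-sharp constant. This is enough to produce circuits. The circuits and reflection symmetry then give the sharp constant.

### 7.1 Proof of Proposition 3.1

**Lemma 7.1.** *Let $N=L^k$, $Q:=(0,\frac12)^2$ and $Q_N:=NQ\cap\mathbb Z^2$. There is $c>0$ such that $\liminf_k\mathrm{Var}_{Q_N}\langle h,f\rangle\ge c\,(f,G^Qf)$ for all $f\in C_c^\infty(Q)$.*

*Proof.* Consider the model at temperature $T/4$ on the torus of side $N$. Its state space is the lattice $\mathbb L$ of integer functions modulo constants. Let $\Pi$ be the projection onto functions that are odd in both coordinates. It is orthogonal for the Dirichlet form, and $\mathbb L$ is a sublattice of $\Pi\mathbb L\oplus(1-\Pi)\mathbb L$. So variances of doubly odd test functions increase when $\mathbb L$ is replaced by $\Pi\mathbb L$.

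An element of $\Pi\mathbb L$ is one quarter of the odd extension of an integer function $\varphi$ on $Q_N$. Its Dirichlet energy is one quarter of that of $\varphi$, where some boundary edges have length $\frac12$ if $N$ is odd. So $\varphi$ is a DG field at temperature $T$ in a domain $\preceq Q_N$.

Hence $\mathrm{Var}_{Q_N}\langle h,f\rangle$ is at least the torus variance, at temperature $T/4$, of the odd extension of $f$. By (2.1), this tends to $4g(T/4)(f,G^Qf)$. ∎

By (3.1) and approximation in the Green norm, the lemma extends to averages over balls and over segments. Every large ball or square contains a translate of some $Q_N$ of comparable size. So the lower bound is available at all scales.

*Proof of Proposition 3.1(1).* Let $\mathcal S_l:=(-l,l)\times(-w,w)$, and let $X_j$ be the average of $h$ over the $j$-th column. By (3.1), in any such strip,
$$EX_j^2\le C,\qquad EX_j^4\le C,\qquad E(X_j-X_0)^2\le C|j|/w.$$
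By Lemma 7.1, $E_{\mathcal S_w}X_0^2\ge c$. Hence $E_{\mathcal S_w}X_0X_j\ge c/2$ for $j=\lfloor\epsilon w\rfloor$ with $\epsilon$ small.

Given column zero, the two halves of $\mathcal S_l$ are independent and have mirror-image laws. With (C2), this gives
$$E_{\mathcal S_{2l}}X_0X_{2j}\ge E_{\mathcal S_l}X_{-j}X_j=E_{\mathcal S_l}\big[E(X_j\,|\,\text{column }0)^2\big]\ge c\,\big(E_{\mathcal S_l}X_0X_j\big)^2.$$
After boundedly many doublings, $E_{\mathcal S_{Kw}}X_0X_j\ge c$ for a constant $K$ and some $j\ge10w$.

By (C2), only configurations in which the two columns are connected contribute to this expectation. By the Cauchy–Schwarz inequality, they are connected with probability at least $c$.

Place four such strips around the origin, with their axes at distance $3w$ from it. By (C1), four crossings that together contain a circuit occur with probability at least $c^4$ in any annulus containing the strips. ∎

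*Proof of Proposition 3.1(2).* The idea is that a unique crossing cluster would fix the sign of the field at all scales.

Let $s_i:=4^is_0$ for $1\le i\le J$, and put $\delta:=e^{-s_J}$. Let $Y_i$ be $s_i^{-1/2}$ times the average of $h$ over $B(x,re^{-s_i})$. Take $s_0$ large depending on $A$, and then $r$ large. By Lemma 7.1, (3.1) and (3.2), with constants that do not depend on $A$,
$$EY_i^2\ge c,\qquad EY_i^4\le C,\qquad E\Big(\sum_iY_i\Big)^2\le C\sum_{i,j}\frac{s_i\wedge s_j}{\sqrt{s_is_j}}\le CJ.$$
In particular, $E|Y_i|\ge c$.

Let $\mathcal G$ be the event that some cluster joins $B(x,\delta r)$ to $B(x,r)^c$ and contains a circuit around $x$ in $B(x,r)\setminus B(x,\delta r)$. By planarity, such a cluster is unique. Given this cluster, the rest of the field is therefore a DG field with zero boundary values on it.

On $\mathcal G$, let $Y_i'$ be the contribution of this remaining field to $Y_i$. By (3.2), $E(|Y_i'|;\mathcal G)\le Cs_0^{-1/2}$. The variables $Y_i-Y_i'$ all have the same sign, so on $\mathcal G$
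$$\sum_i|Y_i|\le\Big|\sum_iY_i\Big|+2\sum_i|Y_i'|.$$
Taking expectations gives
$$c\le CJ^{-1/2}+Cs_0^{-1/2}+CP(\mathcal G^c)^{1/2}.$$
Thus $P(\mathcal G^c)\ge c$ for large $J$ and $s_0$.

By part (1) and (C1), applied to disjoint annuli, the probability that there is no circuit is at most $Ce^{-cs_J}$. If there is a circuit and $\mathcal G$ fails, then $B(x,\delta r)\not\leftrightarrow B(x,r)^c$. This proves the claim. ∎

### 7.2 Cutting the torus

Let $\mathbb T$ be the torus of side $N=L^k$. For $i=1,2$, let $\mathcal L_i$ be the circle $\{x_i=0\}$, let $\Sigma_i$ be its $N/20$-neighborhood, and put $\mathcal E_i:=\{\mathcal L_i\not\leftrightarrow\Sigma_i^c\}$.

Suppose that $S$ is a connected set of diameter at least $\epsilon N$ that is disjoint from $\Sigma_i$. Cover $\mathcal L_i$ by boundedly many small balls. Proposition 3.1(2) and positive association give

$$P_{\mathbb T\setminus S}(\mathcal E_i)\ge c(\epsilon).\tag{7.1}$$

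We need a version of this without the pinned set. Let $\mathbb Q$ be the $\sigma$-finite law of $h+k$, where $h$ is pinned at one vertex and $k$ is distributed by counting measure on $\mathbb Z$. It is proportional to the Gibbs weight, so (C3) holds for it. For any weighted average $\bar h$ of the field, $\mathbb Q(\bar h\in[j,j+1))=1$.

**Lemma 7.2.** *For large $N$ we have $\mathbb Q(\mathcal E_1)\ge c$.*

*Proof.* Reveal the vertices of $\mathcal L_1$ in order, together with their clusters. Stop after the first cluster that leaves $\Sigma_1$, or when $\mathcal L_1$ is exhausted. The revealed set is connected and has diameter at least $N/20$. On its part outside $\Sigma_1$, the field has a constant sign. Let $\mathcal D$ be the event that the revealed set is $\eta N$-dense.

Let $Y,Y'$ be smooth averages of $h$ over two disjoint macroscopic balls outside $\Sigma_1$. By (2.1), the event $\mathcal H:=\{Y\in[1,2),\ Y'\le-1\}$ has $\mathbb Q(\mathcal H)\ge c$.

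Let $y,y'$ be the contributions of the revealed set to $Y,Y'$. They have the same sign. On $\mathcal D$, by (3.1), the remainders $Y-y$ and $Y'-y'$ are conditionally sub-Gaussian with a variance parameter $v$ that tends to zero with $\eta$. For small $\eta$, it follows that
$$\mathbb Q\big(\mathcal D,\ y\in[j,j+1)\big)\le2\,\mathbb Q\big(Y\in[j-1,j+2)\big)=6.$$
On $\mathcal H$, one of the two remainders has absolute value at least $\max\{1,|y|-2\}$. So
$$\mathbb Q(\mathcal H\cap\mathcal D)\le24\sum_{j\in\mathbb Z}\exp\Big\{-\frac{\max\{1,|j|-3\}^2}{2v}\Big\}.$$
This tends to zero with $\eta$. Hence $\mathbb Q(\mathcal D^c)\ge c$ for some small $\eta$.

By the pigeonhole principle, with $\mathbb Q$-mass at least $c$ the revealed set misses a deterministic ball $B(x,2r)$, where $r:=\eta N/4$. Proposition 3.1(2), applied to the remaining field, gives
$$\mathbb Q\big(B(x,\delta r)\not\leftrightarrow B(x,r)^c\big)\ge c.$$
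By translation invariance we may now place $x$ far from $\Sigma_1$. Reveal only the clusters of $S:=B(x,\delta r)$. On the event in the last display they avoid $\Sigma_1$, so (C1) and (7.1) complete the proof. ∎

### 7.3 Proof of Proposition 3.3

By (3.1) and Hölder's inequality, a change of the test function that is small in the Green norm has a small effect on the Laplace transform. We use this without further comment.

*STEP 1: From the torus to the cylinder.* Let $u$ be supported in $\{|z_1-\frac12|<\frac1{10}\}$, and put $Y:=e^{X_u}$. The reflection $x_1\mapsto2\lfloor N/4\rfloor-x_1$ exchanges two halves of the torus. One half contains $\Sigma_1$, and $Y$ depends only on the other. Let $Y^*$ be the reflection of $Y$. Let $\Psi$ be the conditional expectation of $Y$ given $\tilde h$ on the first half. It is invariant under shifts of the height.

Given $\tilde h$ on the fixed set of the reflection, the two halves are independent and have mirror-image laws. So $E\Psi^2=E(YY^*)$. The function $u$ and its reflection have disjoint supports, so (2.1) gives $E(YY^*)-(EY)^2\to0$. Therefore

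$$\Psi-EY\to0\quad\text{in }L^2.\tag{7.2}$$

Let $\bar h$ be the average of $h$ over the strip $N/10\le x_1\le N/5$, and let $\mathcal G:=\mathcal E_1\cap\{|\bar h|\le A\}$. Reveal the clusters of $\mathcal L_1$. On $\mathcal E_1$, the variable $\bar h$ is conditionally centered with bounded variance. Hence
$$(1-C/A^2)\,\mathbb Q(\mathcal E_1)\le\mathbb Q(\mathcal G)\le2A+1.$$
By monotonicity in (3.1), the conditional expectation of $Y$ on $\mathcal E_1$ is at most $E_{\mathbb T\setminus\mathcal L_1}Y$. The event $\mathcal G$ depends only on the first half, so (7.2) yields
$$\mathbb Q(\mathcal G)\,EY+o(1)=\mathbb Q(Y;\mathcal G)\le\mathbb Q(\mathcal E_1)\,E_{\mathbb T\setminus\mathcal L_1}Y\le\mathbb Q(\mathcal E_1)\,EY.$$
Divide by $\mathbb Q(\mathcal E_1)$, which is bounded below by Lemma 7.2. Letting $N\to\infty$ and then $A\to\infty$ shows that (2.1) holds under $P_{\mathbb T\setminus\mathcal L_1}$ for all such $u$.

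*STEP 2: From the cylinder to the square.* Suppose in addition that $u$ is supported in $\{|z_2-\frac12|<\frac1{10}\}$. Repeat the argument under $P_{\mathbb T\setminus\mathcal L_1}$, reflecting the second coordinate. Step 1 gives (7.2). By (7.1) and (C1), the event $\mathcal E_2$ has probability bounded below, and no truncation is needed. Thus (2.1) holds for these $u$ in the square $\mathbb T\setminus(\mathcal L_1\cup\mathcal L_2)$.

*STEP 3: General domains.* Let $O^N$ converge to $D$, and let $u\in C_c^\infty(D)$. Embed $O^N$ in a much larger torus. By (3.1) and the second case of (2.1),

$$\limsup\ \log E_{O^N}e^{X_u}\le\pi g\int|\nabla u|^2.\tag{7.3}$$

So, on any finite-dimensional space of such functions, every limit point of the quadratic forms
$$u\mapsto2\pi g\int|\nabla u|^2-\mathrm{Var}_{O^N}X_u$$
is nonnegative.

Suppose that the support of $u$ is small enough relative to its distance from $D^c$. Then $O^N$ contains a square whose side is a power of $L$, is comparable with $N$, and has the support near its center. By Step 2 and monotonicity, the limit form vanishes at $u$.

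The null set of a nonnegative quadratic form is a linear space. By a partition of unity, the form therefore vanishes at every $u\in C_c^\infty(D)$. The lower bound in (3.1) now shows that (7.3) holds with a limit and with equality.

This proves the proposition for $f=-\Delta u$. Such functions are dense in the norm $(f,G^Df)^{1/2}$. Since $(V^N)^c$ is connected, the invariance principle and the Beurling estimate [LL] give
$$2\pi N^{-4}\sum_{x,y}f(x/N)\,G_{O^N}(x,y)\,f(y/N)\ \longrightarrow\ (f,G^Df),\qquad f\in C_c(\mathbb C).$$
So the upper bound in (3.1) controls the error of the approximation, and the proposition follows for all $f$. ∎
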